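\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}

\title{Quasisymmetric Rigidity of $\ell^p$ via Martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use a random-reveal martingale to prove an interpolation inequality for
$L^p$-valued functions of a sign matrix. It implies that for $2<p<\infty$
a Banach space that is quasisymmetrically equivalent to $\ell^p$, even
locally, is isomorphic to $\ell^p$. This settles V\"ais\"al\"a's
classification problem for these spaces.
\end{abstract}

\maketitle

\section{Introduction}

Quasisymmetric maps between metric spaces were defined by Tukia and
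V\"ais\"al\"a \cite{TV}. Given a homeomorphism $\eta$ of $[0,\infty)$, an
injection $F$ between subsets of Banach spaces is
\emph{$\eta$-quasisymmetric} if
$$
\frac{\|F(x)-F(y)\|}{\|F(x)-F(z)\|}
\le
\eta\left(\frac{\|x-y\|}{\|x-z\|}\right)
\qquad\text{whenever }x\ne z.
$$
Two sets are quasisymmetrically equivalent if there is such a bijection
between them. In his work on quasiconformal maps in infinite dimensions,
V\"ais\"al\"a \cite{V} raised the problem of classifying Banach spaces,
and the Lebesgue spaces in particular, up to this equivalence.

Naor \cite{Naor} found the first obstruction. Using the sharp metric
cotype inequality of \cite{MN08}, he showed that if $X$ embeds
quasisymmetrically into a space $Y$ of nontrivial type, then the infimal
cotype of $X$ is at most that of $Y$. Sharp metric cotype has since been
proved for further targets \cite{EMN,CWX,JLW}. Some hypothesis on $Y$ is
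needed, since snowflakes of arbitrary metric spaces embed into spaces of
finite cotype \cite{Universal}.

This obstruction does not separate spaces of equal cotype. For uniform
homeomorphisms much more is known: they preserve finite-dimensional
subspaces, by Ribe's theorem \cite{Ribe}, and they determine $\ell^p$,
$1<p<\infty$, up to isomorphism, by a theorem of Johnson, Lindenstrauss
and Schechtman \cite{JLS}. Both proofs start from a Lipschitz estimate at
large distances, and the definition of quasisymmetry gives no such
estimate at any scale. To our knowledge, no infinite-dimensional Banach
space was known to be determined by its quasisymmetric structure, and it
was not known whether $\ell^p$ and $L^p$ are quasisymmetrically
equivalent.

We prove quasisymmetric versions of both theorems in the setting of $L^p$,
$p>2$.

\begin{theorem}[Quasisymmetric rigidity]\label{thm:main}
Let $2<p<\infty$, and let $Y$ be a closed subspace of $L^p$ that is not
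isomorphic to a Hilbert space. Suppose that a nonempty open subset of a
Banach space $X$ is quasisymmetrically equivalent to an open subset of
$Y$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each of $X$ and $Y$ is crudely finitely representable in the other.
\item If $Y=L^p$, then $X$ is isomorphic to a complemented subspace of
$L^p$.
\item If $Y=\ell^p$, then $X$ is isomorphic to $\ell^p$.
\end{enumerate}
\end{theorem}

In particular, the open unit balls of $\ell^p$ and $L^p$ are not
quasisymmetrically equivalent, although the Mazur maps show that they are
uniformly homeomorphic. We do not treat $p\le2$, and we do not determine
which complemented subspaces occur in (ii).

The missing Lipschitz estimate comes from the following inequality. For a
sign matrix $\sigma$, let $\sigma^{[j]}$ be $\sigma$ with its $j$th row
negated, and let $E_T$ denote averaging over a set $T$ of entries.

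\begin{theorem}[Row-flip inequality]\label{thm:cube}
Let $2\le p<\infty$, $n,N\in\mathbb N$ and
$g:\{-1,1\}^{n\times N}\to L^p(\mu)$. Let $T$ be a uniformly random
$n$-element subset of $[n]\times[N]$, and put
$\Delta(g)=(\E_T\|g-E_Tg\|_p^p)^{1/p}$. Then
$$
\Bigg(\frac1n\sum_{j=1}^n
\E_\sigma\big\|g(\sigma)-g(\sigma^{[j]})\big\|_{L^p(\mu)}^p\Bigg)^{1/p}
\le
4\Delta(g)+5\left(\frac Nn\right)^{1/p}\Delta(g)^{2/p}\,\|g\|_p^{1-2/p}.
$$
\end{theorem}

The method of proof is taken from Areshidze \cite{Areshidze}, who obtained
the sharp metric $X_p$ inequality by exposing coordinates in random order
and bounding the conditional variance of the resulting martingale with
Bessel's inequality. There the martingale is stopped early. Here we
examine a single step near its end, and exchangeability converts that step
into a bound for all the derivatives together. Comparing a whole row with
about one entry from every row goes back to the metric
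Kwapie\'n--Sch\"utt inequality of Naor and Schechtman \cite{NS}, and we
use the Mazur map as in Matou\v sek's extrapolation \cite{Matousek}. A
related statement, that no proper snowflake of $\ell^p$ embeds
bi-Lipschitzly into $L^p$ when $p>2$, is to the best of our recollection
due to Eskenazis and Naor (see \cite{Eskenazis}). We neither use it nor
claim it.

Because the exponent $2/p$ is less than one, Theorem~\ref{thm:cube} forces
a quasisymmetric map from $\ell^p$ to $L^p$ to be Lipschitz on average.
This is enough for differentiation, and it also gives a linearization
theorem for embeddings, stated as Theorem~\ref{thm:embedding}. The final
steps follow the plan of \cite{HM,JLS}.

Section~2 collects notation and the results that we quote.
Theorem~\ref{thm:cube} is proved in Section~3. Section~4 linearizes
quasisymmetric embeddings, and Section~5 deduces Theorem~\ref{thm:main}.

\section{Preliminaries}

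Banach spaces are real, $B_X$ is the closed unit ball of $X$,
$[n]=\{1,\ldots,n\}$ and $L^p=L^p[0,1]$. We write $a\lesssim b$ if
$a\le Cb$, where $C$ depends only on $p$, on the moduli $\eta$ and on the
ambient Banach spaces. It never depends on points, scales or
finite-dimensional subspaces. We write $a\asymp b$ if
$a\lesssim b\lesssim a$.

\subsection{Functions of a sign matrix}

The set $\{-1,1\}^{n\times N}$ carries the uniform probability measure.
An $L^p(\mu)$-valued function $g$ on it is regarded as a real function of
$(\sigma,\omega)$, and $\|g\|_p$ is its norm with respect to the product
measure. For an entry $c$, let $\partial_ch(\sigma)=h(\sigma)-h(\sigma')$,
where $\sigma'$ is $\sigma$ with the entry $c$ negated. Put
$\partial_{[j]}h(\sigma)=h(\sigma)-h(\sigma^{[j]})$. A set $A$ of entries
meets at most $|A|$ rows, so the Walsh expansion gives
\begin{equation}\label{eq:walsh}
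\sum_{j=1}^n\|\partial_{[j]}h\|_2^2
\le4\sum_A|A|\,\|\widehat h(A)\|_{L^2(\mu)}^2
=\sum_c\|\partial_ch\|_2^2 .
\end{equation}

For $p\ge2$ let $\Psi(a)=a|a|^{p/2-1}$. Since
$\Psi'(a)=\frac p2|a|^{p/2-1}$ is nondecreasing in $|a|$,
\begin{equation}\label{eq:mazur}
|a-b|^p\le2^{p-2}|\Psi(a)-\Psi(b)|^2,
\qquad
|\Psi(b+a)-\Psi(b-a)|\le p|a|\,(|a|+|b|)^{p/2-1}.
\end{equation}

\subsection{Quasisymmetric maps}

Inverses and compositions of quasisymmetric maps are quasisymmetric, with
moduli depending only on the original ones \cite{TV}. Translations and
dilations of the domain or the range do not change $\eta$.

Let $F:X\to Y$ be $\eta$-quasisymmetric, put $H=\eta(1)\ge1$, and define
$$
\varphi_F(x,t)=\sup_{\|y-x\|\le t}\|F(y)-F(x)\|,\qquad t>0.
$$
For $v\ne0$ and $\lambda,t>0$, the definition and the triangle inequality
give
\begin{align}
\varphi_F(x,\lambda\|v\|)&\le\eta(\lambda)\,\|F(x+v)-F(x)\|,
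\label{eq:q1}\\
\varphi_F(x,\lambda t)&\le\eta(\lambda)\,\varphi_F(x,t),
\label{eq:q2}\\
\varphi_F(x',t)&\le2\eta(1+\lambda)\,\varphi_F(x,t)
\qquad\text{if }\|x-x'\|\le\lambda t.
\label{eq:q3}
\end{align}
In particular $F$ is continuous. If $2^\beta=\max\{2,\eta(2)\}$, then
iterating \eqref{eq:q2} gives
\begin{equation}\label{eq:q4}
\varphi_F(x,Kt)\le(2K)^\beta\varphi_F(x,t),\qquad K\ge1.
\end{equation}

\subsection{Subspaces of $L^p$}

From now on, except in Section~3, $2<p<\infty$. An \emph{$L^p$-space} is a
space $L^p(\mu)$ for an arbitrary measure $\mu$. A space $X$ is
\emph{crudely finitely representable} in $Y$ if its finite-dimensional
subspaces embed linearly into $Y$ with uniformly bounded distortion. When
this holds for $X=\ell^p$, we say that $Y$ \emph{contains $\ell^p_k$
uniformly}.

We use the following standard facts; see \cite{BL,Heinrich}.
Ultraproducts of $L^p$-spaces are $L^p$-spaces. An ultrapower $X_\U$
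contains $X$ and is finitely representable in $X$. A space that is crudely
finitely representable in an $L^p$-space is isomorphic to a subspace of
one. A separable subspace of an $L^p$-space embeds into $L^p$, and does so
complementably if it is complemented. Each finite-dimensional subspace of
an $L^p$-space lies in a subspace that is $2$-isomorphic to some
$\ell^p_k$. Finally, a Lipschitz map from an open subset of a
finite-dimensional space into a reflexive space is differentiable almost
everywhere.

We also quote three theorems.

\begin{theorem}[Kadec--Pe\l czy\'nski \cite{KP}]\label{thm:KP}
A closed subspace of $L^p$ that is not isomorphic to a Hilbert space
contains an isomorphic copy of $\ell^p$.
\end{theorem}

\begin{theorem}[Johnson--Odell \cite{JO}]\label{thm:JO}
Let $X$ be an infinite-dimensional closed subspace of $L^p$ containing no
isomorphic copy of $\ell^2$. Then $X$ embeds isomorphically into $\ell^p$.
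If $X$ is complemented in $L^p$, then $X$ is isomorphic to $\ell^p$.
\end{theorem}

\begin{theorem}[Kalton--Randrianarivony {\cite[Theorem~4.2]{KR}}]
\label{thm:KR}
Let $f$ map the increasing $k$-tuples of positive integers into $\ell^p$,
and suppose that $f$ is $L$-Lipschitz, $L>0$, for the Hamming metric. Then
there is an infinite set $\mathbb M\subseteq\mathbb N$ such that the image
of the tuples from $\mathbb M$ has diameter at most $3Lk^{1/p}$.
\end{theorem}

We apply the last theorem in the following form. Call a map $\Phi$ on
$\frac14B_X$ a \emph{$(C,m)$-embedding} if
$$
C^{-1}\|y-y'\|\le\|\Phi(y)-\Phi(y')\|\le C\|y-y'\|
\qquad\text{whenever }\|y-y'\|\ge1/m.
$$

\begin{lemma}\label{lem:nol2}
If, for some $C$ and every $m\ge2$, there is a $(C,m)$-embedding of
$\frac14B_X$ into $\ell^p$, then $X$ contains no isomorphic copy of
$\ell^2$.
\end{lemma}

\begin{proof}
Suppose that $(e_i)\subseteq X$ is equivalent to the basis of $\ell^2$.
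After scaling $(e_i)$, all the points
$y_{\bar n}=k^{-1/2}\sum_{j=1}^ke_{n_j}$, $n_1<\dots<n_k$, lie in
$\frac14B_X$. Fix $k$, and take a $(C,m)$-embedding $\Phi$ with $m$ so
large that distinct points $y_{\bar n}$ are at distance at least $1/m$.
Then $f(\bar n)=\Phi(y_{\bar n})$ is $O(k^{-1/2})$-Lipschitz, while the
images of disjoint tuples are at distance bounded below independently of
$k$. Since $k^{1/p-1/2}\to0$, this contradicts Theorem~\ref{thm:KR}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cube}}

Let $(\pi_1,\ldots,\pi_{nN})$ be a uniformly random ordering of the
entries, independent of $\sigma$. Set
$$
\mathcal F_r=\sigma\text{-algebra generated by }
\pi_1,\ldots,\pi_r,\sigma_{\pi_1},\ldots,\sigma_{\pi_r},
\qquad
M_r=\E[g\mid\mathcal F_r].
$$
Conditional expectations are taken for fixed $\omega$. In this section,
norms include integration in $\pi$, $\sigma$ and $\omega$.

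Fix $r=nN-n+1$. The set $T$ of entries still hidden at time $r-1$ is a
uniformly random $n$-element set, and $M_{r-1}=E_Tg$. Hence
$\|g-M_{r-1}\|_p=\Delta(g)$. Since
$M_r-M_{r-1}=\E[g-M_{r-1}\mid\mathcal F_r]$, it follows that
\begin{equation}\label{eq:close}
\|g-M_r\|_p\le2\Delta(g).
\end{equation}

For $c\in T$ let $a_c=\E[\sigma_cg\mid\mathcal F_{r-1}]$, so that
$$
M_r=M_{r-1}+\sigma_{\pi_r}a_{\pi_r}.
$$
Given $\mathcal F_{r-1}$, the signs $(\sigma_c)_{c\in T}$ are orthonormal
and have mean zero. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_{c\in T}a_c^2\le V^2,
\qquad\text{where }V^2=\E[(g-M_{r-1})^2\mid\mathcal F_{r-1}].
\end{equation}
Conditional Jensen gives $\|V\|_p\le\Delta(g)$. It also gives
$\|V\|_p\le\|g\|_p$, because $V^2\le\E[g^2\mid\mathcal F_{r-1}]$.

As a function of $\sigma$, the variable $M_r$ is determined by the
unordered set $S=\{\pi_1,\ldots,\pi_r\}$, and it depends only on the
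entries in $S$. Given $S$, the entry $\pi_r$ is uniform in $S$. Therefore
$$
\sum_c\|\partial_c\Psi(M_r)\|_2^2
=r\,\|\partial_{\pi_r}\Psi(M_r)\|_2^2
=r\,\big\|\Psi(M_{r-1}+a_{\pi_r})-\Psi(M_{r-1}-a_{\pi_r})\big\|_2^2 .
$$
On the other hand, given $\mathcal F_{r-1}$, the entry $\pi_r$ is uniform
in $T$. Using \eqref{eq:mazur}, \eqref{eq:bessel} and H\"older's
inequality, we get
$$
\begin{aligned}
\sum_c\|\partial_c\Psi(M_r)\|_2^2
&\le\frac{rp^2}{n}\int\E\sum_{c\in T}
a_c^2\,(|a_c|+|M_{r-1}|)^{p-2}\,d\mu\\
&\le Np^2\int\E\big[V^2(V+|M_{r-1}|)^{p-2}\big]\,d\mu\\
&\le Np^2\,\Delta(g)^2\,(2\|g\|_p)^{p-2}.
\end{aligned}
$$
The first inequality in \eqref{eq:mazur} and \eqref{eq:walsh} now yield
$$
\sum_{j=1}^n\|\partial_{[j]}M_r\|_p^p
\le2^{p-2}\sum_{j=1}^n\|\partial_{[j]}\Psi(M_r)\|_2^2
\le p^24^{p-2}N\,\Delta(g)^2\,\|g\|_p^{p-2}.
$$
By \eqref{eq:close},
$\|\partial_{[j]}g\|_p\le4\Delta(g)+\|\partial_{[j]}M_r\|_p$ for every
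$j$. Since $(p^24^{p-2})^{1/p}=4(p/4)^{2/p}\le5$, Minkowski's inequality
finishes the proof. \qed

\section{Deduction of linear embeddings}

The first lemma supplies the Lipschitz estimate on average.

\begin{lemma}\label{lem:average}
Suppose that $X$ contains $\ell^p_k$ uniformly, and let $F:X\to L^p(\mu)$
be $\eta$-quasisymmetric. For all $0<s\le t$ there is a random vector
$\xi\in tB_X$, taking finitely many values, such that
$$
\big(\E\,\varphi_F(x+\xi,s)^p\big)^{1/p}
\lesssim\frac st\,\varphi_F(x,t)
\qquad\text{for every }x\in X.
$$
\end{lemma}

\begin{proof}
Let $\varepsilon\in(0,1)$ be a constant to be chosen, and put
$$
n=\lfloor(t/s)^p\rfloor,\qquad N=\lceil(2t/\varepsilon s)^2\rceil,
\qquad\text{so that}\qquad
\frac Nn\le\frac{16}{\varepsilon^2}\left(\frac st\right)^{p-2}.
$$
The space $\ell^p_n(\ell^2_N)$ is isometric to a subspace of $L^p$, so it
$2$-embeds into some $\ell^p_k$. Hence there is a linear map
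$U:\ell^p_n(\ell^2_N)\to X$ with $\|z\|/\lambda\le\|Uz\|\le\|z\|$, where
$\lambda$ depends only on $X$. Define
$$
\xi=\xi(\sigma)=t\,n^{-1/p}N^{-1/2}\,U\sigma\in tB_X .
$$
Fix $x$, and let
$$
g(\sigma)=F(x+\xi(\sigma))-F(x),
\qquad
A=\big(\E\,\varphi_F(x+\xi,s)^p\big)^{1/p}\in(0,\infty).
$$
Then $\|g\|_p\le\varphi_F(x,t)$. Negating a row moves $\xi$ by at least
$s/\lambda$. By \eqref{eq:q1}, the left side of Theorem~\ref{thm:cube} is
therefore at least $A/\eta(\lambda)$.

To estimate $\Delta(g)$, let $T_j$ be the part of $T$ in row $j$, and put
$$
K_T=\Big(\frac1n\sum_{j=1}^n|T_j|^{p/2}\Big)^{1/p}\ge1.
$$
A given set of $i$ entries lies in $T$ with probability at most $N^{-i}$.
Thus $\E2^{|T_j|}\le\sum_i\binom Ni N^{-i}\le e$, and by Jensen's
inequality every moment of $K_T$ is bounded independently of $n$ and $N$.
Changing the signs in $T$ moves $\xi$ by at most
$2tN^{-1/2}K_T\le\varepsilon sK_T$. By \eqref{eq:q4} and \eqref{eq:q2},
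$$
\|g(\sigma)-E_Tg(\sigma)\|_{L^p(\mu)}
\le(2K_T)^\beta\,\eta(\varepsilon)\,\varphi_F(x+\xi(\sigma),s).
$$
Since $T$ and $\sigma$ are independent,
$\Delta(g)\le C_1\eta(\varepsilon)A$, where $C_1$ depends only on $p$ and
$\eta$.

Choose $\varepsilon$ with $8C_1\eta(\varepsilon)\eta(\lambda)\le1$. The
term $4\Delta(g)$ in Theorem~\ref{thm:cube} can then be absorbed into the
left side, and we obtain
$$
A\lesssim A^{2/p}\left(\frac st\,\varphi_F(x,t)\right)^{1-2/p}.
$$
Because $p>2$, this proves the lemma.
\end{proof}

One more average, along a segment, gives a matching lower bound.

\begin{lemma}\label{lem:bilip}
Let $X$ and $F$ be as in Lemma~\ref{lem:average}, with $F$ taking values
in a closed subspace $Y$ of $L^p(\mu)$. There is $C$ such that for every
$m\ge2$ there is a random vector $\zeta_m\in X$, on a finite probability
space $\Omega_m$, for which
$$
\Phi_m(y)=F(y+\zeta_m)-F(\zeta_m)
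$$
is a $(C,m)$-embedding of $\frac14B_X$ into $L^p(\Omega_m;Y)$.
\end{lemma}

\begin{proof}
Normalize $\varphi_F(0,1)=1$. By \eqref{eq:q2} and \eqref{eq:q3},
$\varphi_F(x,1/2)\asymp\varphi_F(x,1)\asymp1$ whenever $\|x\|\le2$. Take
$\xi$ from Lemma~\ref{lem:average} with $s=1/m$ and $t=1$. Fix a unit
vector $v$, and let $\zeta_m=\xi+(l/m)v$, where $l$ is uniform in
$\{0,\ldots,m-1\}$ and independent of $\xi$.

Let $y,y'\in\frac14B_X$ and $d=\|y-y'\|\in[1/m,1/2]$. Divide the segment
$[y,y']$ into at most $2md$ pieces of length at most $1/m$. Applying
Lemma~\ref{lem:average} to each piece, for each value of $l$, gives
$\|\Phi_m(y)-\Phi_m(y')\|\lesssim d$.

For the lower bound, fix $\xi$ and write $y_l=y+\xi+(l/m)v$ and
$i=\lfloor md\rfloor$. For $0\le a<i$, follow the points
$y_a,y_{a+i},y_{a+2i},\ldots$ until the index is at least $m$. The steps
have length at most $d$, and the last point is at distance at least $1/2$
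from $y_a$. Hence, by \eqref{eq:q1},
$$
\sum_{\substack{0\le l<m\\ l\equiv a\ (\mathrm{mod}\ i)}}\varphi_F(y_l,d)
\ge\frac{\varphi_F(y_a,1/2)}{H}\gtrsim1.
$$
Summing over $a$ gives $\E\,\varphi_F(y+\zeta_m,d)\gtrsim i/m\ge d/2$.
Another application of \eqref{eq:q1} shows that
$\|\Phi_m(y)-\Phi_m(y')\|\gtrsim d$.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $X$, $Y$ and $F$ be as in Lemma~\ref{lem:bilip}. For every nonzero
finite-dimensional subspace $E\subseteq X$ and every $\delta>0$, there are
$x\in X$, $r>0$ and a linear map $A:E\to Y$ such that
$$
\|F(x+re)-F(x)-Ae\|\le\delta\,\varphi_F(x,r),\qquad e\in B_E.
$$
In particular, $X$ is crudely finitely representable in $Y$.
\end{lemma}

\begin{proof}
The maps $\Phi_m$ are uniformly bounded. Along a free ultrafilter on
$\mathbb N$ they define a bi-Lipschitz map $\Phi$ from $\frac14B_E$ into
the ultraproduct of the spaces $L^p(\Omega_m;Y)$. This is a closed
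subspace of an $L^p$-space, so $\Phi$ is differentiable at an interior
point $y$. Choosing representatives on a basis of $E$, we represent the
derivative by linear maps $A_m:E\to L^p(\Omega_m;Y)$.

Let $\kappa\in(0,1/2]$, let $\mathcal N$ be a finite $\kappa$-net of
$B_E$, and let $e_0\in E$ be a unit vector. Since $\Phi$ is bi-Lipschitz,
for small $r>0$ we have
$$
\sum_{e\in\mathcal N}\|\Phi(y+re)-\Phi(y)-r\Phi'(y)e\|^p
<\kappa^p\,\|\Phi(y+re_0)-\Phi(y)\|^p .
$$
This strict inequality also holds for $\Phi_m$ and $A_m$, for some $m$,
and hence at some point of $\Omega_m$. Let $x$ and $A$ be the values of
$y+\zeta_m$ and $rA_m$ at that point. Then
$$
\|F(x+re)-F(x)-Ae\|\le\kappa\,\varphi_F(x,r),\qquad e\in\mathcal N,
$$
and consequently $\|A\|\le4\varphi_F(x,r)$. By \eqref{eq:q2} and
\eqref{eq:q3}, the error at an arbitrary $e\in B_E$ is at most
$(5\kappa+2\eta(2)\eta(\kappa))\varphi_F(x,r)$. It remains to take
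$\kappa$ small.

For a unit vector $e\in E$, \eqref{eq:q1} now gives
\begin{equation}\label{eq:iso}
(H^{-1}-\delta)\,\varphi_F(x,r)\le\|Ae\|\le(1+\delta)\,\varphi_F(x,r),
\end{equation}
which proves the last assertion.
\end{proof}

\begin{theorem}[Linearization of embeddings]\label{thm:embedding}
Let $2<p<\infty$, and suppose that $X$ contains $\ell^p_k$ uniformly. If
$X$ embeds quasisymmetrically into $L^p$, respectively into $\ell^p$, then
$X$ is isomorphic to a subspace of $L^p$, respectively of $\ell^p$.
\end{theorem}

\begin{proof}
The space $X$ is separable, so the first statement follows from
Lemma~\ref{lem:affine}. If the target is $\ell^p$, then
$L^p(\Omega_m;\ell^p)$ is isometric to $\ell^p$. By
Lemmas~\ref{lem:bilip} and~\ref{lem:nol2}, $X$ contains no copy of
$\ell^2$, and Theorem~\ref{thm:JO} applies.
\end{proof}

Thus neither $L^p$ nor $\ell^p\oplus\ell^2$ embeds quasisymmetrically into
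$\ell^p$. The hypothesis on $X$ cannot be dropped, because a snowflake of
$\ell^q$ embeds into $\ell^p$ for every $q<p$ \cite{AB}.

\section{Deduction of Theorem~\ref{thm:main}}

In Theorem~\ref{thm:main} we do not know in advance that $X$ contains
$\ell^p_k$ uniformly, nor that it embeds linearly into an $L^p$-space. The
next lemma removes this difficulty. It uses averaging over translations,
in the spirit of Aharoni, Maurey and Mityagin \cite{AMM}.

\begin{lemma}\label{lem:sandwich}
Suppose that $Z$ contains $\ell^p_k$ uniformly, and that $G:Z\to X$ and
$F:X\to L^p(\mu)$ are $\eta$-quasisymmetric. Then $X$ is isomorphic to a
subspace of an $L^p$-space.
\end{lemma}

\begin{proof}
Consider pairs $i=(E,R)$, where $E\subseteq X$ is a nonzero
finite-dimensional subspace and $R\ge1$. Let $\nu_i$ be the measure
$e^{-\|x\|/R}\,dx$ on $E$. By \eqref{eq:q4}, $\varphi_F(x,t)$ grows at
most polynomially in $x$. We may therefore define
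$$
\psi_i(t)=c_i\Big(\int\varphi_F(x,t)^p\,d\nu_i(x)\Big)^{1/p},
\qquad
\Lambda_i(y)=c_i\big(F(\cdot+y)-F(\cdot)\big)\in L^p(\nu_i;L^p(\mu))
$$
for $t>0$ and $y\in E$, with $c_i$ chosen so that $\psi_i(1)=1$. Put
$\Lambda_i(y)=0$ for $y\notin E$. Translation by $y\in E$ changes the
density of $\nu_i$ by a factor of at most $e^{\|y\|/R}$.

Pass to the limit along an ultrafilter for which $E$ exhausts $X$ and
$R\to\infty$. By \eqref{eq:q1} and \eqref{eq:q2}, we obtain a
nondecreasing function $\psi:(0,\infty)\to(0,\infty)$ and a map $\Lambda$
from $X$ into an $L^p$-space such that, for $y\ne y'$,
\begin{equation}\label{eq:transform}
\psi(\lambda t)\le\eta(\lambda)\psi(t),
\qquad
\frac{\psi(\|y-y'\|)}{H}\le\|\Lambda(y)-\Lambda(y')\|\le\psi(\|y-y'\|).
\end{equation}
In particular $\Lambda$, and hence $\Lambda\circ G$, is quasisymmetric.
Subdividing a segment shows that
\begin{equation}\label{eq:subadd}
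\frac{\psi(\tau)}{\tau}\le2H\,\frac{\psi(\delta)}{\delta},
\qquad0<\delta\le\tau.
\end{equation}

We claim that $\psi(\tau)/\tau\lesssim\psi(D)/D$ for all $\tau,D>0$. By
\eqref{eq:q1}, the continuous map $G$ is unbounded on each ray. So there
is $w\in Z$ with $\|G(w)-G(0)\|=D$. Put $t=\|w\|$. Then
$\varphi_G(z,t)\asymp D$ whenever $\|z\|\le2t$. Take $\xi$ from
Lemma~\ref{lem:average} for the map $\Lambda\circ G$, with $s=t/m$, and
set
$$
z_l=\frac lm\,w,
\qquad
\delta_l=\|G(z_{l+1}+\xi)-G(z_l+\xi)\|,
\qquad0\le l<m.
$$
Then $\sum_l\delta_l\ge\|G(w+\xi)-G(\xi)\|\gtrsim D$ and
$\delta_l\lesssim\eta(1/m)D$. Choose $m$ so large that the latter bound
forces $\delta_l\le\tau$. By \eqref{eq:subadd}, \eqref{eq:transform} and
Lemma~\ref{lem:average},
$$
D\,\frac{\psi(\tau)}{\tau}
\lesssim\sum_l\E\,\psi(\delta_l)
\lesssim\sum_l\E\,\varphi_{\Lambda\circ G}(z_l+\xi,t/m)
\lesssim\frac1m\sum_l\psi\big(\varphi_G(z_l,t)\big)
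\lesssim\psi(D).
$$
This proves the claim.

It follows that $\psi(t)\asymp t$, so $\Lambda$ is bi-Lipschitz.
Differentiating $\Lambda$ on finite-dimensional subspaces shows that $X$
is crudely finitely representable in an $L^p$-space, and the lemma
follows.
\end{proof}

Next we use surjectivity to construct a projection. Averaging derivatives
for this purpose is a classical device; see \cite{HM} and
\cite[Chapter~7]{BL}.

\begin{lemma}\label{lem:projection}
Let $X$ be a closed subspace of an $L^p$-space, and suppose that $X$
contains $\ell^p_k$ uniformly. If there is a quasisymmetric bijection $F$
from $X$ onto an $L^p$-space $Y$, then $X$ is isomorphic to a complemented
subspace of an $L^p$-space.
\end{lemma}

\begin{proof}
Let $G=F^{-1}$, and let $\eta$ be a modulus for both $F$ and $G$. Fix a
nonzero finite-dimensional subspace $E\subseteq X$, a smooth probability
density $\rho$ on $E$ supported in $\frac12B_E$, and $0<t\le1/(12H)$.
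Apply Lemma~\ref{lem:affine} with $\delta=t$. After translations and
dilations we have $F(0)=0$ and, by \eqref{eq:iso}, a linear map
$A:E\to Y$ with
$$
\|F(e)-Ae\|\le t\quad(e\in B_E),
\qquad
\frac{\|e\|}{2H}\le\|Ae\|\le2\|e\|\quad(e\in E).
$$
For $e\in\frac12B_E$, choose $e'\in B_E$ with $\|e'-e\|=6Ht$. Then
$\|F(e')-F(e)\|\ge t$, so $\varphi_G(F(e),t)\le6H^2t$ by \eqref{eq:q1}.
Using \eqref{eq:q2} and \eqref{eq:q3}, we conclude that
\begin{equation}\label{eq:near}
\|G(y)-e\|\lesssim t
\quad\text{and}\quad
\varphi_G(y,t)\lesssim t
\qquad\text{if }e\in\tfrac12B_E,\ \|y-Ae\|\le3t.
\end{equation}

Choose a subspace $W\subseteq Y$ that contains $A(E)$ and is
$2$-isomorphic to some $\ell^p_k$. Let $u\in E$ have density $\rho$, and
let $\theta\in W$ have a smooth density supported in $tB_W$. For $s<t$,
take $\xi$ from Lemma~\ref{lem:average} for the map $G$. With $u$,
$\theta$ and $\xi$ independent, define
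$$
\Gamma(w)=\E\,G(w+Au+\theta+\xi),\qquad w\in W.
$$
Differentiating the density of $\theta$ and using \eqref{eq:near}, we see
that $\Gamma$ is smooth and that its second derivative on $tB_W$ is
bounded independently of $s$. For a unit vector $w\in W$,
Lemma~\ref{lem:average} and \eqref{eq:near} give
$$
\|\Gamma(sw)-\Gamma(0)\|
\le\E\,\varphi_G(Au+\theta+\xi,s)
\lesssim\frac st\,\E\,\varphi_G(Au+\theta,t)\lesssim s.
$$
Hence, if $s$ is small enough, the linear map $B=\Gamma'(0):W\to X$
satisfies $\|B\|\lesssim1$. For $e\in E$ we have
$$
BAe=-\int_E\E\,G(Av+\theta+\xi)\,\partial_e\rho(v)\,dv,
\qquad
e=-\int_Ev\,\partial_e\rho(v)\,dv,
$$
where $\partial_e$ is the directional derivative. Thus \eqref{eq:near}
gives $\|BAe-e\|\lesssim t\int|\partial_e\rho|$.

We have constructed $A_i,B_i,W_i$ for each pair $i=(E,t)$, and $\rho$
depends only on $E$. Take an ultrafilter $\U$ on these pairs along which
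$E$ exhausts $X$ and $t\sup_{e\in B_E}\int|\partial_e\rho|\to0$. The maps
$A_i$ induce a bounded operator from $X$ to the ultraproduct $(W_i)_\U$,
which is isomorphic to an $L^p$-space. Since $X$ is reflexive,
$(w_i)\mapsto\text{weak-}\lim_\U B_iw_i$ is a bounded left inverse of this
operator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f:D\to D'$ be a bijection between open sets $D\subseteq X$ and
$D'\subseteq Y$, with $f$ and $f^{-1}$ both $\eta$-quasisymmetric. We may
assume that $0\in D$ and $f(0)=0$. Note that $X$ is separable.

We first make the map global. Fix a unit vector $v\in X$, and for large
$i\in\mathbb N$ put
$$
F_i(x)=\frac{f(x/i)}{\|f(v/i)\|}.
$$
Every bounded set eventually lies in the domain of $F_i$, and the same
holds for $F_i^{-1}$. Since $F_i(0)=0$ and $\|F_i(v)\|=1$, we have
$\|F_i(x)\|\le\eta(\|x\|)$. One of the points $0$ and $v$ is at distance
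at least $1/2$ from $x$, and comparing with that point gives
$$
\|F_i(x)-F_i(x')\|\le\eta(2\|x-x'\|)\,\big(1+\eta(\|x\|)\big).
$$
The same bounds hold for $F_i^{-1}$. So, for a free ultrafilter $\U$ on
$\mathbb N$, these maps induce mutually inverse $\eta$-quasisymmetric maps
$$
F:X_\U\to Y_\U,\qquad G:Y_\U\to X_\U .
$$

The space $Y_\U$ is a closed subspace of an $L^p$-space, and it contains
$\ell^p$ by Theorem~\ref{thm:KP}. By Lemma~\ref{lem:sandwich}, $X_\U$ is
isomorphic to a subspace of an $L^p$-space. Linear isomorphisms are
quasisymmetric, so Lemma~\ref{lem:affine} applies to $G$. It shows that
$Y_\U$ is crudely finitely representable in $X_\U$. In particular $X_\U$
contains $\ell^p_k$ uniformly, and therefore Lemma~\ref{lem:affine} also
applies to $F$. This proves (i).

If $Y=L^p$ or $Y=\ell^p$, then $Y_\U$ is an $L^p$-space. By
Lemma~\ref{lem:projection}, $X_\U$ is isomorphic to a complemented
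subspace of an $L^p$-space. The reflexive space $X$ is complemented in
$X_\U$ by the weak limit along $\U$. Being separable, $X$ is isomorphic to
a complemented subspace of $L^p$. This proves (ii).

Finally, let $Y=\ell^p$. Apply Lemma~\ref{lem:bilip} to $F$, and fix $m$.
Representing the finitely many values of $\zeta_m$ by bounded sequences,
we obtain random vectors $\zeta_{m,i}\in X$ on $\Omega_m$. For large $i$,
consider
$$
y\longmapsto F_i(y+\zeta_{m,i})\in L^p(\Omega_m;\ell^p),
\qquad y\in\tfrac14B_X .
$$
One of these maps is a $(2C,m)$-embedding. Otherwise we could choose a
violating pair $y_i,y_i'$ for each $i$, and the points $(y_i)$ and
$(y_i')$ of $\frac14B_{X_\U}$ would contradict Lemma~\ref{lem:bilip}.
Since $L^p(\Omega_m;\ell^p)$ is isometric to $\ell^p$,
Lemma~\ref{lem:nol2} shows that $X$ contains no copy of $\ell^2$. By (i),
$X$ is infinite-dimensional, and we have shown that it is isomorphic to a
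complemented subspace of $L^p$. Theorem~\ref{thm:JO} now gives (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM} I.~Aharoni, B.~Maurey and B.~S.~Mityagin,
\emph{Uniform embeddings of metric spaces and of Banach spaces into
Hilbert spaces}, Israel J. Math. 52 (1985).

\bibitem{AB} F.~Albiac and F.~Baudier,
\emph{Embeddability of snowflaked metrics with applications to the
nonlinear geometry of the spaces $L_p$ and $\ell_p$ for $0<p<\infty$},
J. Geom. Anal. 25 (2015).

\bibitem{Areshidze} N.~Areshidze,
\emph{Sharp metric $X_p$ inequalities via martingales}, arXiv:2608.29367.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss,
\emph{Geometric Nonlinear Functional Analysis, Vol.~1},
Amer. Math. Soc., 2000.

\bibitem{CWX} Q.~Cheng, Y.~Wang and B.~Xiang,
\emph{Sharp metric cotype inequalities for $L_1$ via nonlinear cut
smoothing}, arXiv:2609.08749.

\bibitem{Universal}
\emph{A coarsely and uniformly universal Banach space with finite cotype},
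arXiv:2612.09743.

\bibitem{Eskenazis} A.~Eskenazis,
\emph{Geometric inequalities and advances in the Ribe program},
Ph.D. thesis, Princeton University, 2019.

\bibitem{EMN} A.~Eskenazis, M.~Mendel and A.~Naor,
\emph{Nonpositive curvature is not coarsely universal},
Invent. Math. 217 (2019).

\bibitem{Heinrich} S.~Heinrich,
\emph{Ultraproducts in Banach space theory},
J. Reine Angew. Math. 313 (1980).

\bibitem{HM} S.~Heinrich and P.~Mankiewicz,
\emph{Applications of ultrapowers to the uniform and Lipschitz
classification of Banach spaces}, Studia Math. 73 (1982).

\bibitem{JLW} Y.~Jiao, S.~Luo and L.~Wu,
\emph{The sharp scale inequality for the Schatten trace class},
arXiv:2610.21445.

\bibitem{JLS} W.~B.~Johnson, J.~Lindenstrauss and G.~Schechtman,
\emph{Banach spaces determined by their uniform structures},
Geom. Funct. Anal. 6 (1996).

\bibitem{JO} W.~B.~Johnson and E.~Odell,
\emph{Subspaces of $L_p$ which embed into $\ell_p$},
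Compositio Math. 28 (1974).

\bibitem{KP} M.~I.~Kadec and A.~Pe\l czy\'nski,
\emph{Bases, lacunary sequences and complemented subspaces in the spaces
$L_p$}, Studia Math. 21 (1962).

\bibitem{KR} N.~J.~Kalton and N.~L.~Randrianarivony,
\emph{The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$},
Math. Ann. 341 (2008).

\bibitem{Matousek} J.~Matou\v sek,
\emph{On embedding expanders into $\ell_p$ spaces},
Israel J. Math. 102 (1997).

\bibitem{MN08} M.~Mendel and A.~Naor,
\emph{Metric cotype}, Ann. of Math. 168 (2008).

\bibitem{Naor} A.~Naor,
\emph{An application of metric cotype to quasisymmetric embeddings},
in Metric and Differential Geometry, Progr. Math. 297, Birkh\"auser, 2012.

\bibitem{NS} A.~Naor and G.~Schechtman,
\emph{Pythagorean powers of hypercubes}, Ann. Inst. Fourier 66 (2016).

\bibitem{Ribe} M.~Ribe,
\emph{On uniformly homeomorphic normed spaces}, Ark. Mat. 14 (1976).

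\bibitem{TV} P.~Tukia and J.~V\"ais\"al\"a,
\emph{Quasisymmetric embeddings of metric spaces},
Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980).

\bibitem{V} J.~V\"ais\"al\"a,
\emph{The free quasiworld. Freely quasiconformal and related maps in
Banach spaces}, Banach Center Publ. 48 (1999).

\end{thebibliography}

\end{document}
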